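# Integral CM points on orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

In this paper we prove that a Shimura variety of orthogonal type has only finitely many CM points which are $S$-integral with respect to a fixed special divisor. The result holds in every dimension $n\ge3$, for every finite set $S$ of primes, and for all but finitely many special divisors. No condition is placed on the CM field, on its degree, or on the order by which it acts.

The question is a modular counterpart of Ih's conjecture on integral torsion points [2]. For the modular curve, Habegger [16] proved that only finitely many singular moduli are units, and Bilu, Habegger and Kühne [4] showed that there are none. Herrero, Menares and Rivera-Letelier [18] proved finiteness for $S$-units. We know of two results in higher dimension, both with $S=\emptyset$. Li [20] treated the Hecke correspondences in the square of the modular curve. Habegger and Pazuki [17] treated the locus of products in the Siegel threefold, for maximal orders in cyclic quartic fields with a fixed real quadratic subfield.

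The proofs in [16], [17] and [18] use the equidistribution of Galois orbits of CM points, which is an open problem in general. As in [4], we replace it by an upper bound for the number of conjugates that come very close to the divisor. Our main task is to prove such a bound for all CM points, at every place.

To state the results, let $(L,Q)$ be an even lattice of signature $(n,2)$ with $n\ge3$. Put $V=L_{\mathbb Q}$ and $G=\mathrm{GSpin}(V)$. Let $\mathcal D$ be the space of oriented negative planes in $V_{\mathbb R}$. Let $K$ be an open subgroup of $G(\mathbb A_f)\cap C(\hat L)^\times$, where $C$ denotes the Clifford algebra. The Shimura variety $X$ is defined over $\mathbb Q$, and
$$X(\mathbb C)=G(\mathbb Q)\backslash\mathcal D\times G(\mathbb A_f)/K. \tag{I.1}$$
For $m>0$ and $\mu\in L^\vee/L$, the special divisor $Z(m,\mu)$ consists of the points $[z,g]$ for which $z$ is orthogonal to a vector in
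$$L_g(m,\mu)=\{x\in V\cap g(\mu+\hat L)\ ;\ Q(x)=m\}. \tag{I.2}$$
Examples are the Humbert surfaces and the Noether–Lefschetz divisors in moduli spaces of K3 surfaces.

Let $Y$ be a variety over $\mathbb Q$. A set $\Sigma\subset Y(\overline{\mathbb Q})$ is *$S$-integral* if for every regular function $\phi$ on $Y$ there is an integer $b\ge1$ with $b\phi(\Sigma)\subset\overline{\mathbb Z}[1/S]$. For instance, $\mathcal Y(\overline{\mathbb Z}[1/S])$ is $S$-integral for any model $\mathcal Y$ of finite type. The degrees of the points are not assumed to be bounded.

**Theorem 1.** *There is a constant $m_X$ with the following property. Suppose that $m>m_X$ and $Z(m,\mu)\ne\emptyset$. Then, for every finite set $S$ of primes, every $S$-integral set of CM points of $X\setminus Z(m,\mu)$ is finite.*

**Corollary.** *Let $D$ be a sufficiently large positive discriminant and let $S$ be a finite set of primes. All but finitely many principally polarized CM abelian surfaces over $\overline{\mathbb Q}$ have a reduction, at some place not above $S$, with real multiplication by the order of discriminant $D$.*

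Let $h$ be a Weil height for the Baily–Borel embedding of $X$. For $p\le\infty$ we define in section 4 the $p$-adic proximity $\lambda_p(P)\ge0$ of a CM point $P$ to $Z(m,\mu)$. We write $\operatorname{Av}_P$ for the average over the Galois conjugates of $P$. The next result holds for every $m$.

**Theorem 2.** *Fix $m$, $\mu$, a place $p\le\infty$, and $\delta>0$. For all CM points $P\notin Z(m,\mu)$,*
$$\operatorname{Av}_P\lambda_p\le\delta\,h(P)+O(1).$$

Thus a fixed set of places accounts for a negligible part of the arithmetic intersection of $P$ with $Z(m,\mu)$, apart from a term coming from the cusps. We assume $m$ large in Theorem 1 to make the divisor class positive and the cuspidal term small. The finitely many remaining divisors are not covered, and in particular we claim nothing about the divisor studied in [17]. The proof uses the Brauer–Siegel theorem and is not effective.

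Charles [9] and Shankar, Shankar, Tang and Tayou [25] compare local and global intersection numbers in the opposite situation, where the point is fixed and the divisor varies. Our description of the local terms by elements of a totally real field goes back to Gross and Zagier [15]. For maximal orders it is developed in [8] and [1]. The new ingredient is Theorem 2.2, which applies to arbitrary orders and requires no evaluation of local densities.

The paper is arranged as follows. Sections 0 and 1 are preparatory. Section 2 contains the counting theorem, and section 3 bounds the discriminant of a CM point in terms of its height. In section 4 we study reductions of CM points and prove Theorem 2. Section 5 deals with the cusps, and section 6 completes the proof of Theorem 1.

**Table of contents**

0. Preliminaries on exponential sums and number fields
1. Special divisors and CM points
2. Torus orbits of lattices
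3. Heights of CM points
4. Special endomorphisms of reductions
5. Growth at the cusps
6. The finiteness theorem

**Notation.** We put $(x,y)=Q(x+y)-Q(x)-Q(y)$ and $e(\alpha)=e^{2\pi i\alpha}$. For real $\alpha$, $\|\alpha\|$ is the distance to $\mathbb Z$. Absolute values on number fields are normalized to satisfy the product formula, and $D_E$ is the absolute value of the discriminant of $E$. We fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and into each $\overline{\mathbb Q}_p$. Implied constants may always depend on $X$.

## §0. Preliminaries on exponential sums and number fields

This section contains two elementary facts needed in section 2.

**Lemma 0.1.** *Let $\Phi=\sum_{i\le j}\alpha_{ij}n_in_j+\cdots$ be a real polynomial of degree at most $2$ in $k$ variables. Let $\mathcal B\subset\mathbb Z^k$ be a box with sides $N_i$, and let $0<\theta<1/2$. There is $C=C(k)$ with the following property. If all $N_i\ge\theta^{-C}$ and $|\sum_{\mathcal B}e(\Phi)|\ge\theta|\mathcal B|$, then there is an integer $1\le q\le\theta^{-C}$ with*
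$$\|q\alpha_{ij}\|\le\theta^{-C}(N_iN_j)^{-1}\quad\text{for all } i\le j.$$

*Proof.* Fix the variables other than $n_i,n_j$ so that the remaining sum still has relative size at least $\theta$. Put $\alpha=\alpha_{ij}$ if $i\ne j$, and $\alpha=2\alpha_{ii}$ if $i=j$. Cauchy–Schwarz in the first case, and Weyl differencing in the second, give
$$\sum_{|l|<N_i}\min(N_j,\|l\alpha\|^{-1})\gg\theta^2N_iN_j.$$
So $\|l\alpha\|\ll\theta^{-2}/N_j$ for $\gg\theta^2N_i$ values of $l$. Vinogradov's lemma [14, Lemma 3.2] then gives $q_{ij}\le\theta^{-O(1)}$ with $\|q_{ij}\alpha\|\le\theta^{-O(1)}/(N_iN_j)$. Take $q=2\prod q_{ij}$. ∎

Let $F$ be totally real of degree $d$, let $\mathfrak p$ be a place of $F$, and let $R\ge1$. Put
$$\Xi(R)=\{\xi\in F\ ;\ |\xi|_{\mathfrak p}\le R,\ \ |\xi|_{\mathfrak q}\le1\text{ for all places }\mathfrak q\ne\mathfrak p\}.$$

**Lemma 0.2.** *The set $\Xi(R)$ has $O_d(R)$ elements. All but $O_d(R^{1/2})$ of them generate $F$ and satisfy $|\xi|_{\mathfrak p}>R^{1/2}$.*

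*Proof.* A cube of side $1/2$ in $F_{\mathbb R}$ contains at most one element of each coset of $\mathcal O_F$. If $\mathfrak p$ is real, we need $O(R)$ cubes and one coset. If $\mathfrak p$ is finite, we need $O(1)$ cubes and at most $R$ cosets. This proves the first claim.

Let $F_0$ be a proper subfield, and let $\mathfrak p_0$ be the place below $\mathfrak p$. Either $F$ has a second place above $\mathfrak p_0$, or the local degree is at least $2$. In both cases $\Xi(R)\cap F_0$ lies in the set $\Xi(R^{1/2})$ formed for $F_0$. There are $O_d(1)$ subfields, so the second claim follows from the first. ∎

## §1. Special divisors and CM points

In this section we attach to a CM point the data used later. Until section 6 we assume that $K$ is neat and acts trivially on $C(L)/15C(L)$.

We recall the Kuga–Satake construction, [21, §3], [1, §4]. There is a polarized abelian scheme $A$ over $X$, of dimension $g_0=2^{n+1}$, which defines a finite morphism to a Siegel moduli space. Its homology at $[z,g]$ is
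$$H_g=C(V)\cap gC(\hat L).$$
The space $V$ acts on $C(V)$ by left multiplication, through self-adjoint operators, and
$$\Lambda:=V\cap g\cdot\hat L=V\cap\operatorname{End}(H_g).$$
A vector acts as a quasi-endomorphism of $A_{[z,g]}$ exactly when it is orthogonal to $z$. The space $V$ defines a lisse subsheaf $V_\ell$ of the endomorphisms of the rational $\ell$-adic Tate module.

Let $\nu$ be the exponent of $L^\vee/L$, and put $m_0=\nu^2m$. For $x\in L_g(m,\mu)$ we have $\nu x\in\Lambda$ and $(\nu x)^2=m_0$. We give $Z=Z(m,\mu)$ the divisor structure whose pullback to $\mathcal D$ is the sum of the divisors $x^\perp$, for $x\in L_g(m,\mu)$.

Let $P=[z,g]$ be a CM point. Put $V^0=V\cap z^\perp$, and let $W$ be its orthogonal complement. The space $V^0$ is positive definite. By [27], the Hodge endomorphisms of $W$ form a CM field $E$, with $\dim_EW=1$ and $(\alpha w,w')=(w,\bar\alpha w')$. Let $F$ be the maximal real subfield, of degree $d$. We let $E$ act by zero on $V^0$. The torus $T=\ker N_{E/F}$ acts on $V$ by isometries, trivially on $V^0$. For $x\in V$ define $t(x)\in F$ by
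$$\operatorname{tr}_{F/\mathbb Q}(\xi\,t(x))=(\xi x,x)\qquad(\xi\in F). \tag{1.1}$$

For an embedding $\sigma$ of $E$, choose an eigenvector $w_\sigma\in W_{\overline{\mathbb Q}}$ and put
$$\varepsilon_\sigma=w_\sigma w_{\bar\sigma}/(w_\sigma,w_{\bar\sigma})\in C(V)_{\overline{\mathbb Q}}.$$
These are commuting idempotents, permuted by the Galois group, and $\varepsilon_{\bar\sigma}=1-\varepsilon_\sigma$. The component of $x\in V$ along $w_\sigma$ is $\varepsilon_\sigma x\varepsilon_{\bar\sigma}$. Hence the action of $\alpha\in E$ and the invariant $t$ are given by
$$\alpha\cdot x=\sum_\sigma\sigma(\alpha)\,\varepsilon_\sigma x\varepsilon_{\bar\sigma},\qquad \varepsilon_\sigma x\varepsilon_{\bar\sigma}x\varepsilon_\sigma=\tfrac12\sigma(t(x))\,\varepsilon_\sigma. \tag{1.2}$$
For one embedding $\sigma_0$, the idempotent $\varepsilon=\varepsilon_{\sigma_0}$ is the Hodge projector onto $\operatorname{Lie}A_P$. We write $\bar\varepsilon=1-\varepsilon$.

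The products $\prod_{\sigma\in\Phi}\varepsilon_\sigma$, for the $2^d$ CM types $\Phi$ of $E$, are orthogonal idempotents of equal rank. Their span descends to a central subalgebra $E^\sharp\subset\operatorname{End}^0(A_P)$, over which $C(V)$ is free. This is the total reflex algebra of [1].

Let $N$ be the least positive integer such that $N\varepsilon$ preserves $H_g\otimes\overline{\mathbb Z}$, and define the *discriminant*
$$\Delta(P)=N^2D_E.$$
Then $N\varepsilon_\sigma\in\operatorname{End}(A_P)\otimes\overline{\mathbb Z}$ for all $\sigma$, and therefore
$$N^2\mathcal O_E\Lambda\subset\Lambda,\qquad N^d\mathcal O_{E^\sharp}\subset\operatorname{End}(A_P). \tag{1.3}$$

With a suitable normalization of the Artin map, a finite idele $s$ of $E\simeq\sigma_0(E)$ acts on $P$ by
$$P\mapsto[z,r(s)g],\qquad r(s)=\prod_\sigma(\sigma(s)\varepsilon_\sigma+\varepsilon_{\bar\sigma})\in(E^\sharp\otimes\mathbb A_f)^\times. \tag{1.4}$$
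The element $r(s)$ acts on $V$ by $u=s/\bar s\in T(\mathbb A_f)$, so $\Lambda$ is replaced by $u\Lambda$. We call the set of points (1.4) the *packet* of $P$. The Galois orbit of $P$ over $\mathbb Q$ is a disjoint union of packets. By Hilbert's Theorem 90, averaging a function of $u\Lambda$ over a packet amounts to integrating over the compact group $[T]=T(\mathbb Q)\backslash T(\mathbb A_f)$ with its probability measure. Finally, (1.3) and (1.4) bound the degree of $P$ in terms of $\Delta(P)$.

## §2. Torus orbits of lattices

In this section we show that few lattices in a torus orbit contain a bounded vector whose invariant $t$ is very small at one place. We will apply this to $V$ and also to a definite space, so we start afresh.

Let $V=W\oplus V^0$ be an orthogonal decomposition of a nondegenerate quadratic space of dimension $n+2$, with $V^0$ positive definite. Suppose that $W$ is a line over a CM field $E$, with $(\alpha w,w')=(w,\bar\alpha w')$. Define $F$, $d$, $T$ and $t$ as before. Let $\Lambda\subset V$ be a lattice with $(\Lambda,\Lambda)\subset\mathbb Z$, and let $f\ge1$ be an integer with $f\mathcal O_E\Lambda\subset\Lambda$. Put $\Delta=fD_E$. Let $\mathfrak d$ be the different of $F$.

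Fix $B\ge1$ and $p\le\infty$, and let $\mathfrak p$ be a place of $F$ above $p$. We call $x=(w,a)$ *bounded* if $w\ne0$, $(a,a)\le B$, and $|t(x)|\le B$ at every real place. Constants in this section may depend on $n$, $B$ and $p$.

**Lemma 2.1.** *If $u\in T(\mathbb A_f)$ and $x\in u\Lambda$ is bounded, then $|t(x)|_{\mathfrak p}\gg\Delta^{-d}$.*

*Proof.* By (1.1), $0\ne f\,t(x)\in\mathfrak d^{-1}$. Apply the product formula. ∎

**Theorem 2.2.** *For every $\delta>0$ there is $\eta>0$ with the following property. The set of $u\in[T]$ for which $u\Lambda$ contains a bounded vector $x$ with $|t(x)|_{\mathfrak p}\le\Delta^{-\delta}$ has measure $O_\delta(\Delta^{-\eta})$.*

*Proof.* Otherwise there is a sequence of data with $\Delta\to\infty$ for which the measure is $\Delta^{-o(1)}$. We pass to subsequences freely. All covolumes refer to the bilinear form.

*Step 1. Reduction to a count of congruence classes.* For an $\mathcal O_E$-lattice $\mathfrak a\subset W$, with dual $\mathfrak a^\vee$, put
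$$\mathfrak a_0=\mathfrak a\cap\mathfrak a^\vee=\mathfrak b\mathfrak a,\qquad M=\big(\Lambda\cap(\mathfrak a\oplus V^0)\big)+\mathfrak a_0.$$
Here $\mathfrak b$ is an ideal of $\mathcal O_E$. The lattice $M$ is integral, and $t$ induces a map $M/\mathfrak a_0\to F/\mathfrak d^{-1}$. Let $\Sigma_{\mathfrak a}$ be the number of pairs $(x,t)$, with $x=(w,a)\in M/\mathfrak a_0$ and $t\in F^\times$, such that
$$(a,a)\le B,\quad t\equiv t(x)\bmod\mathfrak d^{-1},\quad |t|\le B\text{ at the real places},\quad |t|_{\mathfrak p}\le\Delta^{-\delta}. \tag{2.1}$$
We claim that, for some $\mathfrak a$,
$$\Sigma_{\mathfrak a}\ge\Delta^{-o(1)}(D_F\,\mathrm N\mathfrak b)^{1/2}. \tag{2.2}$$

Give the maximal compact subgroup $T_0\subset T(\mathbb A_f)$ volume $1$. The group $[T]/T_0$ surjects onto the group of ideal classes of the form $\mathfrak c/\bar{\mathfrak c}$. The ambiguous class number formula and the Brauer–Siegel theorem therefore give
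$$\operatorname{vol}[T]\ge\Delta^{-o(1)}(D_E/D_F)^{1/2}. \tag{2.3}$$
The $T(\mathbb Q)$-orbit of a vector $x=(w,a)$ with $w\ne0$ is determined by $(t(x),a)$. By unfolding, the measure in question is at most
$$\operatorname{vol}[T]^{-1}\sum_{(t,a)}\operatorname{vol}\{u\in T(\mathbb A_f)\ ;\ u^{-1}x\in\hat\Lambda\}, \tag{2.4}$$
where $x$ is a representative with invariants $(t,a)$.

Put $\mathfrak A=\mathcal O_E\Lambda\subset W$. Its covolume is at least $f^{-2d}$, since $f\mathfrak A$ is integral. Each $u$ in (2.4) determines the $\mathcal O_E$-lattice $\mathfrak c\subset\mathfrak A$ generated by $u^{-1}w$, and $\mathfrak c$ determines the coset $uT_0$. The covolume of $\mathfrak c$ is $D_E^{1/2}|\mathrm N(t/2)|$. So the index of $\mathfrak c$ in $\mathfrak A$ depends only on $t$ and is $O(\Delta^{2d})$. By the divisor bound there are $\Delta^{o(1)}$ choices of $\mathfrak c$ for each $t$.

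Let $\mathfrak a$ agree with $\mathfrak c$ at the primes dividing $f$, and with $\mathfrak A$ elsewhere. By Rankin's bound, only $\Delta^{o(1)}$ ideals of norm $O(\Delta^{2d})$ divide a power of $f$. Hence only $\Delta^{o(1)}$ lattices $\mathfrak a$ occur in all.

The ideal $\mathfrak b$ is supported on $f$, because $\mathfrak A$ is integral at the other primes. So $u^{-1}w$ generates $\mathfrak a/\mathfrak a_0$. The vector $u^{-1}x$ defines a class in $M/\mathfrak a_0$ which, together with $t$, satisfies (2.1). Within one coset of $T_0$, each class is attained on a set of volume at most $1/J$, where $J$ is the order of the image of $T_0$ in $(\mathcal O_E/\mathfrak b)^\times$.

Let $\mathfrak D$ be the different of $E/F$, and put $\mathfrak f=\mathcal O_F\cap\mathfrak b\mathfrak D^{-1}$. For $s\in\hat{\mathcal O}_E^\times$, we have $s/\bar s\equiv1\bmod\mathfrak b$ exactly when $s\in\hat{\mathcal O}_F+\mathfrak f\hat{\mathcal O}_E$. Therefore
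$$J\ge\Delta^{-o(1)}\mathrm N\mathfrak f\ge\Delta^{-o(1)}(\mathrm N\mathfrak b/\mathrm N\mathfrak D)^{1/2}.$$
Since $D_E=D_F^2\,\mathrm N\mathfrak D$, this bound, (2.3) and (2.4) prove (2.2).

We fix such an $\mathfrak a$. If $\mathfrak p$ is finite, then $\mathfrak b$ is prime to $\mathfrak p$. Indeed, when $p\mid f$, the localization $\mathfrak a_{\mathfrak p}$ is generated by a vector with $t/2$ integral at $\mathfrak p$.

*Step 2. The number of classes.* Choose a reduced basis $a_1,\dots,a_r$ of the projection of $M$ to $V^0$, with lengths $\rho_1\le\dots\le\rho_r$. Thus $|\sum n_ia_i|\asymp\max|n_i|\rho_i$. Lift $a_i$ to $x_i\in M$. All classes in (2.1) lie in a box
$$\mathcal B=(M\cap W)/\mathfrak a_0+\Big\{\sum n_ix_i\ ;\ |n_i|\le C/\rho_i\Big\}.$$
We may assume that, for some fixed $s\ge0$ and $c>0$,
$$\rho_i\le\Delta^{-c}\quad(i\le s),\qquad\rho_i\ge\Delta^{-o(1)}\quad(i>s).$$
Let $U$ be the span of $a_1,\dots,a_s$. Put
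$$M_U=M\cap(W\oplus U),\qquad M_U^\sharp=M_U^\vee\cap(\mathfrak a\oplus U),\qquad I=[M_U^\sharp:M_U].$$
We have $\mathfrak a^\vee\subset M_U^\vee\subset(\mathfrak a+\mathfrak a^\vee)\oplus U$. With $j=[\mathfrak a+\mathfrak a^\vee:\mathfrak a]$, it follows that
$$\operatorname{covol}(M_U)^2=jI,\qquad\operatorname{covol}(\mathfrak a_0)^2=j\,\mathrm N\mathfrak b.$$
Consequently
$$|\mathcal B|\le\Delta^{o(1)}\frac{\operatorname{covol}(\mathfrak a_0)}{\operatorname{covol}(M_U)}=\Delta^{o(1)}(\mathrm N\mathfrak b/I)^{1/2}. \tag{2.5}$$

*Step 3. A large exponential sum.* Fix $\delta'>0$ with $d^3\delta'<\min(\delta,c)$, and take $R\asymp\Delta^{\delta'}$.

If $\mathfrak p$ is real, put $\pi=q=1$. The elements $t$ in (2.1) lie in $t(x)+\mathfrak d^{-1}$ and in a box with sides $O(1/R),O(1),\dots,O(1)$.

If $\mathfrak p$ is finite, take $R=\mathrm N\mathfrak p^k$ and $q=R$. Choose $\pi\in\mathfrak p^k$ with $\pi\equiv1\bmod\mathfrak b$. Then $(1-\pi)t(x)\in\mathfrak d^{-1}$. So the elements $t$ lie in $\pi t(x)+\mathfrak p^k\mathfrak d^{-1}$ and in a bounded box.

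In both cases, majorize the box by a nonnegative function whose Fourier transform is supported in the dual box. Poisson summation gives
$$\Sigma_{\mathfrak a}\ll\frac{D_F^{1/2}}R\sum_{\xi\in\Xi(R)}\Big|\sum_{x\in\mathcal B}e\big((\pi\xi x,x)\big)\Big|.$$
Compare this with (2.2), (2.5) and Lemma 0.2. We find that $I=\Delta^{o(1)}$, and that the inner sum has size $\Delta^{-o(1)}|\mathcal B|$ for $R\Delta^{-o(1)}$ elements $\xi$. By Lemma 0.2, one of these satisfies
$$F=\mathbb Q(\xi),\qquad|\xi|_{\mathfrak p}>R^{1/2}. \tag{2.6}$$

*Step 4. An endomorphism of $M_U$.* Fix $n_{s+1},\dots,n_r$ so that the remaining sum is still relatively large. Complete $x_1,\dots,x_s$ to a basis of $M_U$ by a basis of $M\cap W$, and set $\rho_i=0$ for the added vectors. The average over $(M\cap W)/\mathfrak a_0$ equals an average over arbitrarily long boxes in the added variables. Lemma 0.1 therefore gives an integer $N_1=\Delta^{o(1)}$ with
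$$\|N_1(\pi\xi x_i,x_j)\|\le\Delta^{o(1)}\rho_i\rho_j$$
for all pairs of basis vectors.

Define $\beta\in\operatorname{End}(U)$ by letting $(\beta a_i,a_j)$ be the difference between $N_1(\pi\xi x_i,x_j)$ and the nearest integer. The basis $a_i$ is reduced, so $\beta$ has operator norm at most $\Delta^{o(1)}$. The map $(N_1\pi\xi,-\beta)$ carries $M_U$ into $M_U^\vee$ and into $\mathfrak a\oplus U$, hence into $M_U^\sharp$.

Put $\zeta=IN_1\xi$ and $\gamma=-I\beta$. Then $(\pi\zeta,\gamma)$ preserves $M_U$. Since $q\zeta\in\mathcal O_F$ and $(1-\pi)\mathfrak a\subset\mathfrak a_0$, the map
$$\psi=(q\zeta,q\gamma)$$
also preserves $M_U$. Let $\Pi\in\mathbb Z[X]$ be the minimal polynomial of $q\zeta$. Its roots have size at most $R\Delta^{o(1)}$.

*Suppose that $s\ge1$.* For $i\le s$, the vector $\Pi(\psi)x_i=\Pi(q\gamma)a_i$ lies in $M\cap U$. Its length is at most $R^d\Delta^{-c+o(1)}<1$, so it vanishes by integrality. Hence $\Pi(q\gamma)=0$, and every conjugate of $\zeta$ is an eigenvalue of $\gamma$. But $\gamma$ preserves a lattice and has norm at most $\Delta^{o(1)}$. So $\zeta$ is an algebraic integer with all conjugates of size at most $\Delta^{o(1)}$. This contradicts (2.6).

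*Suppose that $s=0$.* Take a pair $(x,t)$ satisfying (2.1). The $W$-component $w$ of $x$ lies in $M_U^\sharp$, so $Iw\in M_U$. As $q\zeta$ preserves $M_U$, we get $\operatorname{tr}((q\zeta)^lI^2t)\in\mathbb Z$ for all $l\ge0$. Thus $bt\in\mathcal O_F$ for the integer
$$b=I^2|\operatorname{disc}\Pi|\le R^{d^2}\Delta^{o(1)}.$$
The product formula gives $\Delta^\delta\le(bB)^d\le R^{d^3}\Delta^{o(1)}$. This contradicts the choice of $\delta'$. ∎

## §3. Heights of CM points

In this section we bound $\log\Delta(P)$ by the height of $P$. For maximal orders we follow Colmez [10]. The effect of shrinking the order was computed for elliptic curves in [24] and studied in higher dimension in [23]. We need a uniform estimate, which we derive from the Hodge–Tate map.

Let $A=A_P$ and $H=H_g$. Let $H_0$ be the largest $\mathcal O_{E^\sharp}$-stable sublattice of $H$. It defines an isogeny $\varphi:A_0\to A$, whose degree divides a power of $N$ by (1.3). Let $J\subset J_0$ be the duals of $H$ and $H_0$.

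Let $v$ be a place of $\overline{\mathbb Q}$ above a prime $p$, with $v(p)=1$. For lattices $J_1,J_2$ over its valuation ring, write $v[J_1:J_2]$ for the valuation of the determinant of a map carrying $J_1$ onto $J_2$. Extension of scalars is left implicit. Let $\omega_A$ be the module of invariant differentials of the abelian scheme extending $A$. Put
$$i_v(J)=v[\varepsilon J\oplus\bar\varepsilon J:J],\qquad b_v(\varepsilon)=v[\varepsilon J_0:\varepsilon J],\qquad a_v=v[\omega_{A_0}:\varphi^*\omega_A].$$

**Lemma 3.1.**

(i) $i_v(J)\ge i_v(J_0)$.

(ii) $b_v(\varepsilon)+b_v(\bar\varepsilon)=v(\deg\varphi)-i_v(J)+i_v(J_0)$.

(iii) $a_v=b_v(\varepsilon)+O(1/p)$, *and* $a_v=b_v(\varepsilon)=0$ *if* $p\nmid N$.

*Proof.* (i) For $\mathbb Z_p$-lattices $J_1,J_2$, we have $\varepsilon(J_1+J_2)=\varepsilon J_1+\varepsilon J_2$ and $\varepsilon(J_1\cap J_2)\subset\varepsilon J_1\cap\varepsilon J_2$. The same holds for $\bar\varepsilon$. Hence
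$$i_v(J_1+J_2)+i_v(J_1\cap J_2)\le i_v(J_1)+i_v(J_2).$$
So the lattices minimizing $i_v$ are closed under sums. They are also permuted by $(E^\sharp_p)^\times$. Therefore the $\mathcal O_{E^\sharp}$-span of a minimizer is a minimizer. All $\mathcal O_{E^\sharp}$-stable $\mathbb Z_p$-lattices are isomorphic as modules, so $J_0$ is a minimizer.

(ii) Compute $v[\varepsilon J_0\oplus\bar\varepsilon J_0:J]$ in two ways.

(iii) The Hodge–Tate map $T_p(A^\vee)\otimes\mathcal O_{\mathbb C_p}\to\omega_A\otimes\mathcal O_{\mathbb C_p}$ is functorial. Its cokernel is killed by $p^{1/(p-1)}$ for odd $p$, and by $4$ for $p=2$; see [13, §5]. By $E^\sharp$-equivariance, its image is identified with $\varepsilon J$. The same holds for $A_0$, compatibly with $\varphi$. ∎

**Proposition 3.2.** *For every CM point $P$, we have $\log\Delta(P)\ll h(P)+1$.*

*Proof.* Let $h_{\rm F}$ be the stable Faltings height. Comparison of heights under the Kuga–Satake morphism gives $h_{\rm F}(A)\le Ch(P)+C$.

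The variety $A_0$ is a product of $2^{n+2-d}$ abelian varieties with complex multiplication by $\mathcal O_{E^\sharp}$, of the total reflex type. By [1, §9.3], the height of each factor is $\frac1{2d}\sum_\Phi h_{\rm F}(E,\Phi)$, summed over the CM types of $E$. Let $\mathbf L$ be the completed $L$-function of the character of $E/F$. The averaged Colmez formula, [1], [26], and the Hadamard factorization give
$$2^{-d}\sum_\Phi h_{\rm F}(E,\Phi)=-\frac12\frac{\mathbf L'(0)}{\mathbf L(0)}+O(1)=\frac12\sum_{\mathbf L(\varrho)=0}\operatorname{Re}\frac1\varrho+O(1).$$
All terms of the last sum are nonnegative. By the Riemann–von Mangoldt formula, at least $c\log(D_E/D_F)-O(1)$ zeros have real part at least $1/2$ and bounded imaginary part. Since $D_F^2\le D_E$,
$$h_{\rm F}(A_0)\ge c\log D_E-O(1). \tag{3.1}$$

Let $i(J)$ be the sum over $p$ of $\log p$ times the average of $i_v(J)$ over $v\mid p$. This is $\frac1{2d}$ times the logarithm of the norm of an ideal of $E$ which clears the denominator of $\varepsilon$. Hence $i(J)\ge\frac1{2d}\log N$. On $J_0$, the discriminant of $E^\sharp$ clears the denominator of $\varepsilon$, so $i(J_0)\ll\log D_E$.

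Faltings' isogeny formula [12] reads
$$h_{\rm F}(A)-h_{\rm F}(A_0)=\tfrac12\log\deg\varphi-\sum_p\log p\cdot\operatorname*{Av}_{v\mid p}a_v.$$
The idempotents $\varepsilon$ and $\bar\varepsilon$ are conjugate, so $b_v(\varepsilon)$ and $b_v(\bar\varepsilon)$ have equal averages. Lemma 3.1 now gives
$$h_{\rm F}(A)-h_{\rm F}(A_0)=\tfrac12\big(i(J)-i(J_0)\big)+O(\log\log 3N).$$
The difference $i(J)-i(J_0)$ is nonnegative, and it is also at least $\frac1{2d}\log N-C\log D_E$. So it is at least $\theta(\frac1{2d}\log N-C\log D_E)$ for any $0<\theta\le1$. Take $\theta$ small and add (3.1). ∎

## §4. Special endomorphisms of reductions

In this section we translate proximity to $Z$ into the condition of Theorem 2.2. At the archimedean place, let $x_z$ be the projection of $x$ to $z$, and put $|x_z|^2=-(x_z,x_z)$. For $[z,g]\notin Z$ define
$$\lambda_\infty([z,g])=\max_{x\in L_g(m,\mu)}\log^+|x_z|^{-1}.$$

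Now fix a prime $p$, with valuation $v$ normalized by $v(p)=1$, and a prime $\ell\ne p$. Constants may depend on $p$ and $m$. We use the description of special cycles by special endomorphisms, as in [19] and [21], but we need no good integral model.

Let $\mathcal X$ be the normalization in $X$ of the Siegel moduli scheme over $\mathbb Z_{(p)}$, of level $3$ or $5$ prime to $p$. Both $A$ and $V_\ell$ extend to $\mathcal X$. The scheme $\mathcal Z'$ of symmetric endomorphisms of $A$ with square $m_0$ is finite and unramified over $\mathcal X$. The vectors $\nu x$, for $x\in L_g(m,\mu)$, form an open and closed part of its generic fibre. Let $\mathcal Z$ be the schematic closure of this part.

Let $\breve{\mathbb Q}_p$ be the completed maximal unramified extension of $\mathbb Q_p$. A CM point $P\notin Z$ extends to a point of $\mathcal X(\mathcal O)$, where $\mathcal O$ is the ring of integers of a large finite extension of $\breve{\mathbb Q}_p$. The fibre of $\mathcal Z$ over this point is a disjoint union of boundedly many schemes $\operatorname{Spec}\mathcal O/I_i$. We put
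$$\lambda_p(P)=\max_i v(I_i),$$
or $\lambda_p(P)=0$ if the fibre is empty.

Let $\phi$ be a regular function on $X\setminus Z$, and let $\mathcal I$ be the Fitting ideal of the direct image of $\mathcal O_{\mathcal Z}$. Then $(p\mathcal I)^b\phi\subset\mathcal O_{\mathcal X}$ for some $b$. The pullback of $\mathcal I$ to $P$ is $\prod I_i$, so
$$\log^+|\phi(P)|_p\ll_\phi\lambda_p(P)+1. \tag{4.1}$$

Let $\bar A$ be the reduction of $A=A_P$ over $\overline{\mathbb F}_p$. Put
$$V'=\operatorname{End}^0(\bar A)\cap V_\ell,\qquad\Lambda'=V'\cap\operatorname{End}(\bar A).$$
Elements of $V'$ are symmetric with scalar square. So $Q(x)=x^2$ is a positive definite form on $V'$, integral on $\Lambda'$.

**Lemma 4.1.** (i) *We have $V'=W'\oplus V^0$, where $W'$ is zero or a line over $E$, and $N^2\mathcal O_E\Lambda'\subset\Lambda'$. For the point (1.4), the lattice $\Lambda'$ is replaced by $u\Lambda'$.*

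(ii) *If $W'\ne0$, then some element of the decomposition group of $v$ carries $\sigma_0$ to $\bar\sigma_0$.*

*Proof.* (i) The formulas (1.2) hold on $V_\ell$, and $N\varepsilon_\sigma\in\operatorname{End}(\bar A)\otimes\overline{\mathbb Z}$. So $E$ acts on $V'$, and $N^2\mathcal O_E$ preserves $\Lambda'$. The decomposition follows from the inclusions $V^0\subset V'$ and $V'\otimes\mathbb Q_\ell\subset V_\ell$.

At any given prime, $p$ included, we may replace $r(s)$ by a nearby element of $E^\sharp$. Hence the endomorphism ring of the reduction of the point (1.4) is the conjugate of $\operatorname{End}(\bar A)$ by $r(s)$. This conjugation acts on $V'$ through $u$.

(ii) Let $\mathfrak P$ be the prime of $E$ defined by $v\circ\sigma_0$. By the Shimura–Taniyama formula, Frobenius acts on $W\otimes\mathbb Q_\ell$ by a generator of a nonzero power of $\mathfrak P/\bar{\mathfrak P}$. Some power of Frobenius fixes $W'$, so $\mathfrak P=\bar{\mathfrak P}$. ∎

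**Proposition 4.2.** *There is a constant $C$ with the following property. If $\lambda=\lambda_p(P)>C$, then there is $x\in\Lambda'\setminus V^0$ with $Q(x)=m_0$ and*
$$v(\sigma_0t(x))\ge2\lambda-C.$$

*Proof.* By definition, there is an endomorphism $x$ of $A$ modulo an ideal of valuation $\lambda$ which defines a point of $\mathcal Z$. Every component of $\mathcal Z$ meets the generic fibre. So the reduction of $x$ lies in $\Lambda'$, and $Q(x)=m_0$.

Suppose that $x\in V^0\subset\operatorname{End}^0(A)$. Choose $j\ge1$ with $jx\in\operatorname{End}(A)$. For $\lambda>1$, reduction modulo our ideal is injective on torsion points. So $jx$ kills $A[j]$, and $x\in\operatorname{End}(A)$. This gives an $\mathcal O$-point of $\mathcal Z'$, which does not lie in $\mathcal Z$ because $P\notin Z$. For a fixed $b$, there is a function on $\mathcal Z'$ which vanishes on $\mathcal Z$ and equals $p^b$ on the rest of the generic fibre. Hence $\lambda\le b$. We may therefore assume that $x\notin V^0$.

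By crystalline functoriality, $x$ acts on $\mathbf H_A=H^1_{\rm dR}(A/\mathcal O)$, and it acts rationally on $\mathbf H_{A_0}$. Let $D(A)$ be the valuation of the determinant of the induced map $\omega_A\to\mathbf H_A/\omega_A$. Define $D(A_0)$ in the same way. Since $x$ preserves the Hodge filtration modulo our ideal,
$$D(A)\ge g_0\lambda. \tag{4.2}$$

The index of $\mathbf H_A$ in $\mathbf H_{A_0}$ has valuation $v(\deg\varphi)$. Therefore
$$D(A)=D(A_0)+2a_v-v(\deg\varphi).$$
Lemma 4.1(ii) gives $b_v(\varepsilon)=b_v(\bar\varepsilon)$. By Lemma 3.1 we obtain
$$D(A)\le D(A_0)+O(1). \tag{4.3}$$

It remains to compute $D(A_0)$. In (1.4), inertia acts through units of $\hat{\mathcal O}_{E^\sharp}$, and these preserve $H_0$. So the field of moduli of $A_0$, with a polarization and a level $15$ structure, has bounded ramification at $p$. Thus $A_0$ has good reduction over an extension of $\breve{\mathbb Q}_p$ of bounded degree.

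It follows that a Frobenius twist of $A_0$ modulo $p$, of bounded order, is constant. The relative Frobenius isogenies identify $\mathbf H_{A_0}$ rationally with $\mathbf D\otimes\mathcal O$, where $\mathbf D$ is the Dieudonné module of $\bar A_0$; see [3, §2]. This identification respects endomorphisms, and both it and its inverse have bounded denominators.

Let $d(\varepsilon)$ be the valuation of the determinant of the map $\varepsilon\mathbf D_{\mathcal O}\to\bar\varepsilon\mathbf D_{\mathcal O}$ induced rationally by $x$. Define $d(\bar\varepsilon)$ symmetrically. The $p$-adic valuation of the discriminant of $E^\sharp$ is bounded, so $\varepsilon$ has bounded denominator on $\mathbf D_{\mathcal O}$. Hence
$$D(A_0)=d(\varepsilon)+O(1).$$

By Lemma 4.1(ii), there is an automorphism $\tau$ of an algebraic closure of $\breve{\mathbb Q}_p$ which carries $\varepsilon$ to $\bar\varepsilon$ and lifts the $j$-th power of Frobenius, for some $0\le j<2d$. Let $\mathsf F$ be the Frobenius of $\mathbf D$. The semilinear map $\mathsf F^j\otimes\tau$ commutes with $x$, and $p^j\mathbf D\subset\mathsf F^j\mathbf D\subset\mathbf D$. So $d(\varepsilon)=d(\bar\varepsilon)+O(1)$.

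On the other hand, (1.2) gives $d(\varepsilon)+d(\bar\varepsilon)=g_0\,v(\sigma_0t(x)/2)$. Therefore
$$D(A_0)=\tfrac12g_0\,v(\sigma_0t(x))+O(1).$$
Together with (4.2) and (4.3), this proves the proposition. ∎

*Proof of Theorem 2.* Consider the packet of $P$, and put $\Delta=\Delta(P)$. Let $\mathfrak p$ be the place of $F$ above $p$ defined by $\sigma_0$. If $p=\infty$ we apply section 2 to $\Lambda$, noting that $|\sigma_0t(x)|=|x_z|^2$. If $p$ is finite we apply it to $\Lambda'$ and use Proposition 4.2. In both cases we take $f=N^2$.

At a point of the packet where $\lambda_p$ exceeds a constant, the corresponding lattice contains a vector $x=(w,a)$ with $w\ne0$, $Q(x)=m_0$ and
$$\log|t(x)|_{\mathfrak p}\le-\lambda_p+O(1).$$
We have $2m_0=\operatorname{tr}t(x)+(a,a)$, and $t(x)$ is positive at all real places other than $\mathfrak p$. So $x$ is bounded, with $B$ depending only on $m_0$.

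By Lemma 2.1, $\lambda_p\ll\log\Delta$ on the whole packet. By Theorem 2.2, $\lambda_p\le\delta\log\Delta+O(1)$ outside a proportion $O(\Delta^{-\eta})$ of it. So the average over the packet is at most $\delta\log\Delta+O_\delta(1)$.

All packets in a Galois orbit have the same height. Proposition 3.2 now gives the theorem, after rescaling $\delta$. ∎

## §5. Growth at the cusps

In this section we bound the functions with poles along $Z$, keeping track of the dependence on $m$. Unmarked constants are independent of $m$.

Let $|x|_z^2=(x,x)+2|x_z|^2$ be the majorant. The Witt index $r$ of $V$ is $1$ or $2$. By reduction theory [6], $X(\mathbb C)$ is covered by finitely many Siegel sets. On each of them there is a rational Witt decomposition
$$x=\sum_{i\le r}b_i\mathbf e_i+x_0+\sum_{i\le r}a_i\mathbf f_i,\qquad Q(x)=\sum a_ib_i+Q(x_0),$$
with $x_0$ in an anisotropic subspace, such that
$$|x|_z^2\asymp\sum_{i\le r}(y_i^{-2}b_i^2+y_i^2a_i^2)+|x_0|^2,\qquad y_1\gg y_2\gg1. \tag{5.1}$$
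Here $y_2=1$ if $r=1$.

Let $\alpha$ be the maximum of $|x|_z^{-1}$ over nonzero isotropic $x\in\Lambda$. If $r=2$, let $y$ be the maximum of $|x\wedge x'|_z^{-1}$ over pairs in $\Lambda$ spanning an isotropic plane. If $r=1$, let $y=\alpha$. These are functions on $X(\mathbb C)$, with $\alpha\asymp y_1$ and $y\asymp y_1y_2$.

Let $\omega$ be the line bundle of modular forms of weight one. We take $h(P)=h(s_0(P):s_1(P):\cdots)$, where the $s_j$ form a $\mathbb Q$-basis of the forms of a large weight $k_0$. We may assume that this basis contains cusp forms $F_i$ with no common zero on $X$.

On a Siegel set, the Petersson norms satisfy $\max\|s_j\|\gg1$ and $\|F_i\|\ll e^{-cy}$. Now $h(P)\ge h(P)-h(F(P))$. The right side is a sum of the nonnegative local terms $\log(\max|s_j|/\max|F_i|)$. Keeping only the archimedean ones gives
$$\operatorname{Av}_Py\ll h(P)+1. \tag{5.2}$$

The next lemma uses the method of Eskin, Margulis and Mozes [11].

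**Lemma 5.1.** *There are a bounded invariant probability kernel $\kappa$ of finite range on $\mathcal D$ and a function $Y\asymp y$ such that $\kappa*Y\le Y/2+O(1)$.*

*Proof.* Let $x$ be isotropic, and let $x,x'$ span an isotropic plane. The functions $|x|_z^{-s}$ and $|x\wedge x'|_z^{-s}$ are eigenfunctions of all invariant kernels. Their Laplace eigenvalues are positive multiples of $s(s-n)$ and $s(s-n+1)$, which are negative at $s=1$. So averaging over a small ball has eigenvalues less than $1$ at $s=1$. Let $\kappa$ be a power of this averaging operator with both eigenvalues at most $1/4$.

If $y_2$ is large, one plane realizes $y$ throughout the range of $\kappa$. Otherwise $y\ll\alpha$. Thus
$$\kappa*y\le y/4+C\alpha.$$
If $y_1/y_2$ is large, one vector realizes $\alpha$ throughout the range. Otherwise $\alpha\ll y^{1/2}$. Thus
$$\kappa*\alpha\le\alpha/4+Cy^{1/2}.$$
Take $Y=y+4C\alpha$. ∎

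For a constant $C_1$ that is large in terms of the range of $\kappa$, put
$$\mathcal G([z,g])=\sum_{x\in L_g(m,\mu)}\log^+\frac{C_1\sqrt m}{|x_z|}.$$

**Lemma 5.2.** *We have*
$$\mathcal G\le Cm^{n/2-1/3}y+O_m(1+\lambda_\infty),\qquad\kappa*\mathcal G\le Cm^{n/2-1/3}y+O_m(1).$$

*Proof.* Put $\varrho=C_2\sqrt m$, with $C_2$ large. Only vectors with $|x_z|\le\varrho$ contribute to either function, and they satisfy $|x|_z\ll\sqrt m$. Each of them contributes $O(1)$ to $\kappa*\mathcal G$.

If $y_1\ll\sqrt m$, there are $O_m(1)$ such vectors and both bounds are clear. Otherwise (5.1) forces $a_1=0$. We sort the vectors into cosets of isotropic lattices.

Suppose that $r=2$. The vectors with $a_2=0$ have $Q(x_0)=m$. They fall into $O(m^{(n-3)/2})$ cosets of a lattice in $\langle\mathbf e_1,\mathbf e_2\rangle$. The vectors with $a_2\ne0$ satisfy $a_2b_2=m-Q(x_0)$. They fall into $O(m^{n/2-1+1/6})$ cosets of a lattice in $\langle\mathbf e_1\rangle$. This follows from the divisor bound when $b_2\ne0$, and from the preceding count when $b_2=0$.

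If $r=1$, only cosets of the second kind occur, and the same bound holds. Indeed, we may fix $n-2$ diagonal coordinates of $x_0$ and apply the divisor bound to the remaining anisotropic binary form.

On an isotropic subspace, projection to $z$ is a similarity for the majorant. So a coset contains $O(1+\rho y_1)$ vectors with $|x_z|\le\rho$ in rank one, and $O(1+\rho y_1+\rho^2y)$ in rank two. Integrating against $d\rho/\rho$, we see that a coset contributes to $\mathcal G$ at most $O_m(1+\lambda_\infty)$, plus $O(\varrho y)$ in rank one or $O(\varrho^2y)$ in rank two. Summing over the cosets gives the first bound. The count at $\rho=\varrho$ gives the second. ∎

**Proposition 5.3.** *Let $\phi_i$ be finitely many sections of $\mathcal O_X(aZ)$, regarded as functions, and put $u=\log^+\max|\phi_i|$. Then, outside $Z$,*
$$u\le Ca\,m^{n/2-1/3}y+O\big(\lambda_\infty+\log(2+y)\big).$$
*Here $C$ depends only on $X$, while the implied constant may depend on $m$, $a$ and the $\phi_i$.*

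*Proof.* We first prove the crude bound
$$\kappa*u\ll_\phi y. \tag{5.3}$$
Write the $\phi_i$ as quotients of cusp forms with a common denominator $F$, normalized by $\|F\|\le1$. Then $u\le-\log\|F\|+O(1)$.

Expand $F$ at the cusp $\mathbf e_1$ and choose a nonzero Fourier coefficient. In the Siegel set, the imaginary part of the tube domain variable has size $O(y)$. Hence $-\log\|F(z')\|\ll_F y$ at some real translate $z'$ of $z$. We may take $z'$ at bounded distance from $z$. The sub-mean inequality for $\log|F|$ on a large ball around $z'$ gives (5.3).

Next, each function $z\mapsto\log|x_z|$ is plurisubharmonic, with a logarithmic pole along $x^\perp$. Consider a ball containing the range of $\kappa$ at a given point. On this ball
$$u+a\sum_x\log\frac{|x_z|}{C_1\sqrt m}$$
is plurisubharmonic, where the sum is over the $x\in L_g(m,\mu)$ whose divisors meet the ball. The added terms are negative there. Plurisubharmonic functions satisfy the sub-mean inequality for $\kappa$, as one sees by averaging over the central circle of the stabilizer. Hence
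$$u\le a\mathcal G+\kappa*u.$$

Iterating, we obtain
$$u\le a\mathcal G+a\sum_{j=1}^{k}\kappa^{*j}*\mathcal G+\kappa^{*(k+1)}*u.$$
By Lemma 5.1, $\kappa^{*j}*Y\le2^{-j}Y+O(1)$. Take $k=\lceil\log_2(2+Y)\rceil$ and apply Lemma 5.2 and (5.3). ∎

## §6. The finiteness theorem

In this section we compare the local estimates with the class of $Z(m,\mu)$.

**Lemma 6.1.** *There is $c_0>0$ with the following property. For all large $m$ with $Z=Z(m,\mu)\ne\emptyset$, there are positive integers $a$ and $k\ge c_0am^{n/2}$ such that $\mathcal O(aZ)\otimes\omega^{-kk_0}$ is globally generated on $X$.*

*Proof.* By Borcherds [5] and McGraw [22], the classes of the $Z(m,\mu)$ are the Fourier coefficients of a modular form of weight $1+n/2$ with constant term $-[\omega]$. This form takes values in a finite-dimensional subspace of $\operatorname{Pic}(X_{\mathbb C})_{\mathbb Q}$. Subtracting an Eisenstein series and applying Hecke's bound to the cuspidal part gives
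$$[Z(m,\mu)]=c(m,\mu)[\omega]+O(m^{(n+2)/4}).$$
Since $n\ge3$, we have $c(m,\mu)\gg m^{n/2}$ whenever $\mu+L$ represents $m$ everywhere locally; see [7, §3]. So $[Z]/c(m,\mu)$ tends to $[\omega]$.

The bundle $\omega$ is ample. Hence $[Z]-\frac12c(m,\mu)[\omega]$ is ample for large $m$, and a suitable multiple is globally generated. Global generation descends from $\mathbb C$ to $\mathbb Q$. ∎

*Proof of Theorem 1.* The preimage of an $S$-integral set under a finite morphism is $S$-integral. So we may shrink $K$ as in section 1.

Choose finitely many sections $\eta_i$ over $\mathbb Q$ which generate the bundle of Lemma 6.1. The products $\phi_{ij}=\eta_is_j^k$ are sections of $\mathcal O(aZ)$, hence regular functions on $X\setminus Z$. At a point $P\notin Z$ some $\eta_i$ is nonzero, and for this $i$ the point $(\phi_{i0}(P):\phi_{i1}(P):\cdots)$ has height $kh(P)$. Therefore
$$k\,h(P)\le\sum_{p\le\infty}\operatorname{Av}_P\log^+\max_{i,j}|\phi_{ij}|_p. \tag{6.1}$$

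Let $P$ run through an $S$-integral set of CM points. We bound the right side of (6.1) in three parts.

- The finite primes outside $S$ contribute $O(1)$ in total, by $S$-integrality.
- Each prime in $S$ contributes at most $\delta h(P)+O_\delta(1)$ for every $\delta>0$, by (4.1) and Theorem 2.
- The archimedean place contributes at most $(C'am^{n/2-1/3}+\delta)h(P)+O_\delta(1)$, with $C'$ depending only on $X$. This follows from Proposition 5.3, (5.2), Theorem 2 and the concavity of the logarithm.

Consequently
$$\big(c_0am^{n/2}-C'am^{n/2-1/3}-(|S|+1)\delta\big)\,h(P)\le O_\delta(1).$$
Choose $m_X$ so that Lemma 6.1 applies for $m>m_X$ and $c_0m_X^{1/3}>C'$. This choice is independent of $S$. Taking $\delta$ small, we find that $h(P)$ is bounded.

By Proposition 3.2, $\Delta(P)$ is bounded, and hence so is the degree of $P$. Northcott's theorem completes the proof. ∎

*Proof of the Corollary.* Take $L$ to be the sum of two hyperbolic planes and $(\mathbb Z,x^2)$, and take $K$ maximal. Then $X$ is the coarse moduli space $\mathcal A_2$ over $\mathbb Q$. For the appropriate $\mu$, the divisor $Z(D/4,\mu)$ is the locus with real multiplication by the order of discriminant $D$. Every point of its closure in $\mathcal A_{2,\mathbb Z}$ also has such real multiplication. The CM points which avoid this closure at all places not above $S$ form an $S$-integral set. By Theorem 1 they are finite in number. ∎
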